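\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\id}{\textnormal{Id}}
\newcommand{\db}{d_{\textnormal{bot}}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\ham}{Ham}
\newcommand{\cqfd}{\hfill$\square$\par\medskip}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}}

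\begin{document}

\title{Non-squeezing and spectral invariants for the reduction of symplectic homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Buhovsky and Opshtein that the reduction of a symplectic homeomorphism along a coisotropic submanifold satisfies the non-squeezing theorem. Nothing is assumed on the codimension, the characteristic leaves or the size of the ball. More generally, on a star-shaped domain the reduction preserves Viterbo's spectral invariants, the spectral capacity of every open subset, and the barcodes of pairs of Hamiltonians. The proofs only require the map to be a reduction near each point.
\end{abstract}

\section{Introduction}

Following \cite{BO}, we call a homeomorphism between symplectic manifolds \emph{symplectic} if it is a uniform limit, on compact sets, of symplectic embeddings. Suppose that such a map $h$ sends a coisotropic submanifold $C$ onto a smooth submanifold $C'$. By a theorem of Humili\`ere, Leclercq and Seyfaddini \cite{HLS1} (see \cite{Op1} for hypersurfaces), $C'$ is coisotropic and $h$ maps the characteristic foliation of $C$ to that of $C'$. A transversal $N$ to the first foliation and its image $h(N)$ are then symplectic manifolds, and $h$ restricts to a homeomorphism $\hat h:N\to h(N)$, its \emph{reduction}. The maps that approximate $h$ need not send $C$ to $C'$, so it is unclear in what sense $\hat h$ is symplectic. The following is conjecture 1 in both \cite{BO} and \cite{Op2}.

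\begin{conj}\label{conj}
If a ball $B(a)$ is symplectically embedded in $N$, and its image by $\hat h$ embeds symplectically into the cylinder $Z(A)$, then $a\leq A$.
\end{conj}

The earlier results that we know of are the following.
\begin{itemize}
\item The conjecture holds when $C$ is a hypersurface \cite{BO}. If $\hat h$ is smooth, it is symplectic \cite{BO,HLS2}.
\item The reduction of a symplectic homeomorphism of a torus along a standard coisotropic subtorus preserves spectral invariants \cite{HLS2}.
\item Opshtein \cite{Op2} proves non-squeezing when the leaves are the fibres of a product with a closed non-positively curved manifold. He also proves it, by a camel theorem, for balls of capacity less than a constant $\delta(h)$. This settles the case $\dim N=2$.
\end{itemize}
A version for polydiscs was announced in the preprint \cite{BO2}, but the later paper \cite{Op2} does not count it among the known results, and we make no use of it. Our first result removes all the restrictions above.

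\begin{thm}\label{thm:ns}
Conjecture \ref{conj} holds.
\end{thm}

We deduce it from a stronger statement, whose hypothesis is purely local. Write $w=(x,y)$ for the points of $\R^{2l}=T^*\R^l$.

\begin{defn}\label{def:lr}
A homeomorphism $f:N\to N'$ between symplectic manifolds is a \emph{local reduction} if for each $z_0\in N$ there are an integer $l\geq0$, open sets $\co\subset N\times\R^{2l}$ and $\co'\subset N'\times\R^{2l}$, and a symplectic homeomorphism $h:\co\to\co'$ such that:
\begin{itemize}
\item[(i)] $(z_0,0)\in\co$ and $h(z_0,0)=(f(z_0),0)$,
\item[(ii)] $h(\co\cap\{y=0\})=\co'\cap\{y=0\}$,
\item[(iii)] the $N'$-component of $h(z,x,0)$ is $f(z)$ whenever $(z,x,0)\in\co$.
\end{itemize}
\end{defn}

Every reduction $\hat h$ is a local reduction (lemma \ref{le:lr}). Let $c(H)$ be Viterbo's spectral invariant of a continuous, compactly supported Hamiltonian on $\R^{2k}$ \cite{Vi}. The spectral capacity $c(\Omega)$ of an open set is the supremum of $c(H)$ over the Hamiltonians supported in $\Omega$.

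\begin{thm}\label{thm:spec}
Let $f:U\to U'$ be a local reduction between open subsets of $\R^{2k}$, with $U$ star-shaped. Then
$$c(H\circ f^{-1})=c(H)$$
for every continuous Hamiltonian $H$ with compact support in $[0,1]\times U$. In particular, $c(f(\Omega))=c(\Omega)$ for every open set $\Omega\subset U$.
\end{thm}

Some assumption on $U$ is needed even for smooth maps, since the spectral capacity of a planar annulus depends on the area of its hole. The case $l=0$ applies to homeomorphisms that are only \emph{locally} limits of symplectic embeddings, which are not known to be symplectic homeomorphisms (see \cite{CG}).

Theorem \ref{thm:spec} comes in turn from the invariance of barcodes. For $G\leq H$, let $\cb(G,H)$ be the barcode of the filtered homology of $H$ relative to that of $G$ (see section \ref{sec:pairs}).

\begin{thm}\label{thm:bar}
Under the assumptions of theorem \ref{thm:spec},
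$$\cb(G\circ f^{-1},H\circ f^{-1})=\cb(G,H)$$
for all continuous Hamiltonians $G\leq H$ with compact support in $[0,1]\times U$.
\end{thm}

A question of Opshtein recorded in \cite{HLS2} asks whether reductions always preserve a capacity. Theorem \ref{thm:spec} answers it for the spectral capacity in star-shaped domains. It also has the following formal consequence, with no condition on the domain.

\begin{cor}\label{cor:cap}
There is a normalized symplectic capacity, defined for all symplectic manifolds of dimension $2k$, that is invariant under all local reductions.
\end{cor}

The next statement removes the curvature assumption from \cite[theorem 1]{Op2}. It also shows that the constant $\delta(h)$ of \cite[theorem 2]{Op2} is only needed to make the induced map injective, and injectivity cannot be dropped (remark \ref{rk:inj}).

\begin{cor}\label{cor:prod}
Let $L,L'$ be connected manifolds of the same dimension. Let $h$ be a symplectic homeomorphism between open subsets of $\R^{2k}\times T^*L$ and $\R^{2k}\times T^*L'$ that maps $B(a)\times L$ into $Z(A)\times L'$. If distinct leaves are sent into distinct leaves, which is automatic when $L$ is closed, then $a\leq A$.
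\end{cor}

The proof has three parts. We first show that $f\phi f^{-1}$ preserves barcodes for every compactly supported Hamiltonian diffeomorphism $\phi$ of $U$. This is the only place where $h$ appears, and fragmentation makes the question local. We then apply this to $f\times\id$ and to a diffeomorphism that exchanges the two factors. It follows that $f$ does not change the product of a barcode with a short bar. Finally, this is enough to locate the endpoints of the bars, and a scaling argument takes us from small Hamiltonians to arbitrary ones.

Our tools are the generating functions of Chaperon, Viterbo and Traynor \cite{Ch,Vi,Tr}, and barcodes as in \cite{PS,LSV}. The mixed boundary conditions used in the first part are borrowed from \cite{HLS2}, and go back to \cite{Vi}. The exchange and the scaling are variants of the tricks of Whitehead and Alexander, and multiplying by a short bar is in the spirit of Guillermou's doubling \cite{Gu}.

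We do not decide whether $\hat h$ is itself a symplectic homeomorphism. Nor do we address the localized camel conjecture of \cite{Op2}, which our proof bypasses. Theorem \ref{thm:spec} does not contain the main theorem of \cite{HLS2}, whose Hamiltonians need not be supported in a chart.

\paragraph{Organization of the paper:} Section \ref{sec:gf} sets up the barcodes that we need, and involves no homeomorphisms. Section \ref{sec:inv} proves the conjugation and exchange properties of local reductions. The results stated above are proved in section \ref{sec:rig}.

\paragraph{Notation:}
\begin{itemize}
\item $B(a)=\{\pi|z|^2<a\}$ and $Z(A)=\{\pi|z_1|^2<A\}$ are subsets of $\R^{2k}=\mathbb C^k$, with $k\geq1$.
\item In coordinates $z=(q,p)$, Hamilton's equations are $\dot q=\partial_pH$, $\dot p=-\partial_qH$. The flow is $\phi_H^t$, and $\ham_c(U)$ is the group of time-one maps of smooth Hamiltonians with compact support in $U$.
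\item $\|\cdot\|$ is the uniform norm. The support of a Hamiltonian is the closure of the set of $z$ where it is non-zero for some value of the other variables.
\item For a homeomorphism $f:U\to U'$ and objects with compact support in $U$, we put $H^f:=H\circ f^{-1}$, extended by $0$, and $\phi^f:=f\phi f^{-1}$, extended by the identity.
\item Homology has coefficients in $\Z_2$, and we ignore its grading.
\end{itemize}

\section{Barcodes and generating functions}\label{sec:gf}

\subsection{Preliminaries on barcodes}

A \emph{barcode} is a multiset of non-empty bounded open intervals, only finitely many of which are longer than any given $\eps>0$. Barcodes form a complete metric space for the bottleneck distance $\db$. We use the following standard facts \cite{CSGO}. A persistence module $(V_\tau)_{\tau\in\R}$ has a barcode if it is a limit, for the interleaving distance, of modules with finitely many bars, all bounded. Two $\eps$-interleaved such modules have barcodes at distance at most $\eps$. For $\sigma<\tau$, the rank of $V_\sigma\to V_\tau$ is at least the number of bars that contain $[\sigma,\tau]$, and at most the number of bars whose closure contains it.

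Define the product of two bars by
$$(a,b)\otimes(a',b'):=\big\{(a+a',\,a+a'+\ell),\ (b+b'-\ell,\,b+b')\big\},$$
where $\ell=\min(b-a,b'-a')$, and extend it distributively to barcodes. This product is commutative and $1$-Lipschitz in each factor. Let $I_m$ be the barcode with the single bar $(-m,0)$.

\begin{lemma}\label{le:alg}
Let $\cb,\cb'$ be barcodes and $\Sigma\subset\R$ a compact set.
\begin{itemize}
\item[(i)] If $\cb\otimes I_m=\cb'\otimes I_m$ for all small $m$, and the endpoints of $\cb'$ lie in $\Sigma$, then so do those of $\cb$.
\item[(ii)] If $\cb\otimes I_m=\cb'\otimes I_m$, and no bar of $\cb$ or $\cb'$ is longer than $m$, then $\cb=\cb'$.
\item[(iii)] If $\Sigma$ has empty interior, a continuous path of barcodes with endpoints in $\Sigma$ is constant.
\end{itemize}
\end{lemma}

\pf (i) A bar $(a,b)$ of $\cb$ produces the endpoints $a-m$ and $b$ in $\cb\otimes I_m$. All endpoints of $\cb'\otimes I_m$ are within $m$ of $\Sigma$. Now let $m\to0$.

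(ii) Here $\cb\otimes I_m$ is the union of $\cb$ and of its translate by $-m$, and likewise for $\cb'$. The difference $\Delta(J)$ between the multiplicities of an interval $J$ in $\cb$ and in $\cb'$ thus satisfies $\Delta(J+m)=-\Delta(J)$. It vanishes, because only finitely many bars have a given length.

(iii) For $\sigma<\tau$ outside $\Sigma$, the number of bars containing $[\sigma,\tau]$ is locally constant along the path. These numbers determine the barcode. \cqfd

\subsection{The discrete action}\label{sec:action}

A \emph{Hamiltonian with $d$ multipliers} is a function $K(t,z,\xi)$ on $[0,1]\times\R^{2n}\times\R^d$ with the following property. There is an $R$ such that, for each coordinate $u$ of $(z,\xi)$, the function $K$ is independent of $u$ on $\{u\geq R\}$ and on $\{u\leq-R\}$. In families, $R$ is uniform. If $K$ is smooth, all its derivatives are bounded. If it is continuous, it is the uniform limit of its mollifications.

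Let $K$ be smooth, and let $0=t_0\leq\dots\leq t_\nu=1$ be a subdivision so fine that the flow is $\cc^1$-close to the identity on each interval. A piece of trajectory $\gamma_i$ defined on $[t_i,t_{i+1}]$, going from $(q,p)$ to $(q',p')$, is then determined by $(q,p',\xi)$. Put
$$s_i(q,p',\xi):=p'\cdot(q'-q)-\int_{\gamma_i}(p\,dq-K\,dt).$$
Then $\partial_{p'}s_i=q'-q$ and $\partial_qs_i=p-p'$. If $\theta$ is a multiplier, or a parameter on which $K$ depends, then $\partial_\theta s_i=\int_{\gamma_i}\partial_\theta K\,dt$. Chaperon's \emph{discrete action} \cite{Ch}, here with multipliers, is the following function of $v=(z_0,\dots,z_{\nu-1})$ and $\xi$:
$$S_K:=\sum_j\xi_j+Q(v)-\sum_is_i(q_i,p_{i+1},\xi),\qquad Q(v):=\sum_ip_{i+1}\cdot(q_{i+1}-q_i),$$
where $z_\nu:=z_0$. The formulas above give the following.
\begin{itemize}
\item The critical points of $S_K$ correspond to the \emph{orbits} of $K$. These are the pairs $(\gamma,\xi)$, where $\gamma$ is a trajectory of $K(\cdot,\cdot,\xi)$ with $\gamma(0)=\gamma(1)$ and $\int_\gamma\partial_{\xi_j}K\,dt=1$ for all $j$. The critical value is $\sum\xi_j+\int_\gamma(p\,dq-K\,dt)$.
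\item In a family, $\partial_\theta S_{K^\theta}=-\int_\gamma\partial_\theta K^\theta\,dt$ at the critical point associated with $(\gamma,\xi)$.
\item For a common fine subdivision, $|S_K-S_{K'}|\leq\|K-K'\|$, and $K\leq K'$ implies $S_K\geq S_{K'}$.
\end{itemize}

We also need \emph{mixed boundary conditions}, for Hamiltonians $K(t,z,w,\xi)$ on $\R^{2n}\times\R^{2l}$. We use the same formula, with the extra variables $x_0,\dots,x_{\nu-1}$ and $y_1,\dots,y_\nu$, and with $x_\nu:=0$. The properties above still hold, but the trajectory of an orbit now satisfies
\begin{equation}\label{eq:mixed}
z(0)=z(1),\qquad y(0)=0,\qquad x(1)=0.
\end{equation}
If $K$ does not depend on $w$, the mixed action is the direct sum of the periodic one and of the non-degenerate quadratic form $\sum y_{i+1}\cdot(x_{i+1}-x_i)$.

\begin{lemma}\label{le:def}
Let $S_\theta$, $\theta\in[0,1]$, be a smooth family of functions on a Euclidean space. Assume that $\partial_\theta S$ is bounded, and that the set where $|\nabla S_\theta|\leq\frac12$ and $\partial_\theta S\neq0$ is bounded. If $|\partial_\theta S|\leq\eps$ at all critical points, then for each $\eps'>\eps$ there is a diffeomorphism $\Theta$ with $\|S_1\circ\Theta-S_0\|\leq\eps'$.
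\end{lemma}

\pf By compactness, $|\nabla S_\theta|$ has a lower bound $\kappa>0$ on the set $\{|\partial_\theta S|\geq\eps'\}$. Let $\varrho:\R\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ on $[\kappa,\infty)$. The vector field
$$-\varrho(|\nabla S_\theta|)\,\partial_\theta S\,\frac{\nabla S_\theta}{|\nabla S_\theta|^2}$$
is bounded, hence complete. Along its flow, the derivative of $S_\theta$ is $(1-\varrho)\partial_\theta S$, whose absolute value is at most $\eps'$. \cqfd

We associate with a discrete action $S$ the persistence module
$$V_\tau(S):=H_*\big(\{S<\tau\},\{S<-T\}\big),\qquad T\gg0.$$
In all the cases below, $S$ has no critical value near $-\infty$ and satisfies the Palais--Smale condition there, so the choice of $T$ is irrelevant. Adding a non-degenerate quadratic form in new variables does not change the module.

The subdivision is irrelevant too, up to arbitrarily small interleavings. Indeed, moving the $t_i$ gives a family with $\partial_\theta S=0$ at the critical points, to which lemma \ref{le:def} applies. Repeating a point $t_i=t_{i+1}$ adds, after a linear change of variables, the non-degenerate form $(p_{i+1}-p_i)\cdot(q_{i+1}-q_i)$.

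We say that $S$ is \emph{confined} if $\{|\nabla S|\leq\frac12\}$ is bounded. We say that $K$ is \emph{localized} if $d\geq1$ and $K$ vanishes for large $|z|$. The action of a localized Hamiltonian is confined, for both boundary conditions and uniformly in families. To see this, suppose that $|\nabla S_K|\leq\frac12$. The differences between consecutive points are then bounded, and so are the $w_i$ in the mixed case. Moreover $\partial_{\xi_j}S_K\neq1$ for all $j$. Hence $\xi$ is bounded, and one of the pieces $\gamma_i$ meets the support of $K$.

Let $d\geq 1$ and let $S_K$ be confined. A small compactly supported perturbation turns it into a Morse function with finitely many critical points. It is also at bounded distance from $Q+\sum\xi_j$, whose module vanishes. Thus $V(S_K)$ has a barcode, which we denote by $\cb(K)$. We have $\db(\cb(K),\cb(K'))\leq\|K-K'\|$, so $\cb$ extends to continuous localized Hamiltonians. By lemma \ref{le:def}, a smooth family $(K^\theta)_{\theta_0\leq\theta\leq\theta_1}$ with uniformly confined actions satisfies
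\begin{equation}\label{eq:slide}
\db\big(\cb(K^{\theta_0}),\cb(K^{\theta_1})\big)\leq(\theta_1-\theta_0)\,\sup\Big|\int_\gamma\partial_\theta K^\theta\,dt\Big|,
\end{equation}
where the supremum runs over all $\theta$ and all orbits of $K^\theta$.

Finally, if $K,K'$ are smooth and localized, the action of $K(t,z,\xi)+K'(t,z',\xi')$ is the direct sum $S_K\oplus S_{K'}$. The filtered Morse complex of a direct sum is the tensor product of the two complexes, so we have the K\"unneth formula (see \cite{PSS})
\begin{equation}\label{eq:kunneth}
\cb(K\oplus K')=\cb(K)\otimes\cb(K').
\end{equation}

\subsection{Spectral invariants and pairs of Hamiltonians}\label{sec:pairs}

Let now $H$ be a smooth compactly supported Hamiltonian on $\R^{2k}$, without multipliers. The set $\spec H$ of critical values of $S_H$ is compact, has measure zero and contains $0$. Along an unbounded sequence on which $\nabla S_H\to0$, we eventually have $S_H=Q\to0$, after extraction. So the Palais--Smale condition holds at all non-zero levels, and $V_\tau(S_H)$ is locally constant outside $\spec H$.

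The space $V_\tau(Q)$ is zero for $\tau\leq0$ and is a line for $\tau>0$. As $|S_H-Q|\leq\|H\|$, the space $V_\tau(S_H)$ is canonically this same line $V_\infty$ for large $\tau$. Viterbo's invariant is
$$c(H):=-\inf\{\tau\;|\;V_\tau(S_H)\to V_\infty\text{ is non-zero}\}.$$

\begin{fact}[\cite{Vi}]\label{fact}
\begin{itemize}
\item[(i)] $c(H)-c(G)\leq\int_0^1\max(H_t-G_t)\,dt$. In particular $c$ is monotone, and extends to continuous compactly supported Hamiltonians.
\item[(ii)] $c(H)\geq0$, and $-c(H)\in\spec H$ when $H$ is smooth.
\item[(iii)] $c(B(a))=c(Z(a))=a$.
\end{itemize}
\end{fact}

For smooth compactly supported $G\leq H$, put
$$W_\tau:=H_*\big(\{S_H<\tau\},\{S_G<\tau\}\big).$$
This module is locally constant outside $\spec G\cup\spec H$. The map $W_\sigma\to W_\tau$ vanishes when $\tau-\sigma\geq\|H-G\|$, because then $\{S_H<\sigma\}\subset\{S_G<\tau\}$. Hence $W_\tau=0$ for $\tau\ll0$, and there is an exact sequence
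\begin{equation}\label{eq:les}
\dots\to V_\tau(S_G)\to V_\tau(S_H)\to W_\tau\to V_\tau(S_G)\to\dots
\end{equation}

We now express $W$ by means of a multiplier. Fix a smooth non-decreasing function $\lambda$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\eta>0$, consider the localized Hamiltonian
$$K_\eta[G,H]:=G+\lambda(\xi/\eta)(H-G).$$

\begin{lemma}\label{le:cone}
The modules $W$ and $V(S_{K_\eta[G,H]})$ are $\eta$-interleaved.
\end{lemma}

\pf Write $S=S_{K_\eta[G,H]}$. Let $\bar S(v,\xi)$ be $\xi+S_G(v)$ for $\xi\leq0$, and $\xi+S_H(v)$ for $\xi>0$. The set $\{\bar S<\tau\}$ is the union of the open sets
$$P=\{\xi<\tau-S_G(v)\}\quad\text{and}\quad P'=\{0<\xi<\tau-S_H(v)\}.$$
The set $P$ is contractible, and the pair $(P',P\cap P')$ is homotopy equivalent to $(\{S_H<\tau\},\{S_G<\tau\})$. By excision, $\widetilde H_*(\{\bar S<\tau\})\simeq W_\tau$, naturally in $\tau$.

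We have $\bar S\leq S$ and $S(v,\xi+\eta)\leq\bar S(v,\xi)+\eta$. The sublevel sets of $S$ and $\bar S$ therefore map to each other, by inclusion and by translation in $\xi$. Both $S-\xi$ and $\bar S-\xi$ are non-increasing in $\xi$, so the two compositions are homotopic to inclusions, through translations. Hence $\widetilde H_*(\{S<\tau\})$ is $\eta$-interleaved with $W$. This module is constant for $\tau\ll0$, so it vanishes there, and it coincides with $V(S)$. \cqfd

It follows that $W$ has a barcode $\cb(G,H)$, which is $1$-Lipschitz in $(G,H)$. We extend it to continuous pairs $G\leq H$, noting that mollification preserves the order. For all such pairs,
\begin{equation}\label{eq:eta}
\db\big(\cb(G,H),\cb(K_\eta[G,H])\big)\leq\eta.
\end{equation}

A \emph{bump} is a smooth compactly supported function $\chi:\R^{2k}\to[0,1]$ that is a non-increasing function of the distance to some point, equals $1$ near that point, and has no critical value other than $0$ and $1$.

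\begin{lemma}\label{le:pairs}
Let $G\leq H$ be continuous compactly supported Hamiltonians.
\begin{itemize}
\item[(i)] No bar of $\cb(G,H)$ is longer than $\|H-G\|$. If $G$ and $H$ are smooth, the endpoints lie in $\spec G\cup\spec H$.
\item[(ii)] If $c(G)<c(H)$, some bar of $\cb(G,H)$ contains $(-c(H),-c(G))$.
\item[(iii)] If $\chi$ is a bump and $m>0$ is small enough, then $c(m\chi)=m$ and $\cb(0,m\chi)=I_m$. For such $m$, if $G\leq m\chi$ and $\|G\|<m/8$, no bar of $\cb(G,m\chi)$ that contains $-m/2$ extends beyond $-c(G)$.
\item[(iv)] Let $\chi:\R^{2k}\to[0,1]$ be continuous, compactly supported, and equal to $1$ on some ball. For small $m>0$, $c(m\chi)=m$ and $(-m,0)$ is a bar of $\cb(0,m\chi)$.
\end{itemize}
\end{lemma}

\pf The assertions on continuous Hamiltonians in (i)--(iii) pass to uniform limits, so we may assume there that $G$ and $H$ are smooth. Point (i) was observed above.

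(ii) Let $-c(H)<\sigma<\tau<-c(G)$, and take a class in $V_\sigma(S_H)$ with non-zero image in $V_\infty$. Its image in $V_\tau(S_H)$ does not come from $V_\tau(S_G)$. By \eqref{eq:les}, $W_\sigma\to W_\tau$ is non-zero. Only finitely many bars are longer than a given length, so letting $\sigma\to-c(H)$ and $\tau\to-c(G)$ gives the result.

(iii) For small $m$ we can take $\nu=1$. Then $Q=0$ and $S_{\theta m\chi}=-s^\theta$, where $s^\theta$ generates $\phi^\theta_{m\chi}$. The smooth family $-s^\theta/\theta$ joins $-m\chi$ to $S_{m\chi}$, and its critical points and values do not move. By lemma \ref{le:def}, $V_\tau(S_{m\chi})$ vanishes for $\tau<-m$, and maps isomorphically to $V_\infty$ for $\tau>-m$, $\tau\neq0$. With \eqref{eq:les}, this gives the first assertion.

For the second, let $\tau>-c(G)$ with $\tau\neq0$, and note that $\tau>-m/8$. We show that $W_{-m/2}\to W_\tau$ vanishes. The map $V_{-m/2}(S_G)\to V_{-m/4}(S_G)$ factors through $V_{-3m/8}(Q)=0$. By \eqref{eq:les}, the image of $W_{-m/2}$ in $W_\tau$ therefore comes from $V_\tau(S_{m\chi})$. But $V_\tau(S_G)\to V_\tau(S_{m\chi})\simeq V_\infty$ is onto, so $V_\tau(S_{m\chi})\to W_\tau$ is zero.

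(iv) The function $\chi$ lies above a bump, so $c(m\chi)=m$ by (iii) and fact \ref{fact}.(i). Then apply (i) and (ii). \cqfd

\section{Two invariance properties}\label{sec:inv}

We now show that local reductions have the following two properties. We use freely that $f\times\id$ is a local reduction whenever $f$ is.

\begin{prop}[Conjugation]\label{prop:conj}
Let $f:U\to U'$ be a local reduction between open subsets of $\R^{2n}$, and let $\phi\in\ham_c(U)$. Then $\cb(K\circ\phi^f)=\cb(K)$ for every continuous localized Hamiltonian $K$ on $\R^{2n}$.
\end{prop}

\begin{prop}[Exchange]\label{prop:swap}
Let $f:U\to U'$ be a local reduction between open subsets of $\R^{2k}$. Let $X$ be a compact set, star-shaped with respect to $0$, and $X_0$ a closed ball centred at $0$, such that $X+X_0\subset U$. If $K$ and $K_0$ are continuous Hamiltonians with one multiplier, supported in the interiors of $X$ and $X_0$ respectively, then
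$$\cb(K^f)\otimes\cb(K_0)=\cb(K)\otimes\cb(K_0^f).$$
\end{prop}

\subsection{Proof of proposition \ref{prop:conj}}

\step{Step 1: Localizing $\phi$.} Fix $z_0\in U$, and take $h:\co\to\co'$ as in definition \ref{def:lr}. Choose open balls $B\ni z_0$ and $D\ni0$, and a smooth compactly supported function $\beta$ on $\R^{2l}$ equal to $1$ on $D$, such that $\overline B\times\supp\beta\subset\co$. Since $h(B\times D)$ is a neighbourhood of $(f(z_0),0)$, there are a ball $B_0\subset B$ around $z_0$ and $r>0$ with
\begin{equation}\label{eq:box}
f(B_0)\times\{|w|\leq r\}\subset h(B\times D).
\end{equation}

The diffeomorphisms $\phi$ for which the proposition holds form a group. By the fragmentation lemma \cite{Ba}, $\ham_c(U)$ is generated by the groups $\ham_c(B_0)$, as $z_0$ varies. We may thus assume that $\phi=\phi_G^1$, with $G$ supported in one ball $B_0$. Cutting the time interval into short pieces, we may also assume that $G$ is as $\cc^1$-small as we wish. By continuity of $\cb$, we may take $K$ smooth.

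\step{Step 2: Lifting the isotopy.} Put $\psi^s:=(\phi_G^s)^f$ and $\tilde G_s(z,w):=\beta(w)G_s(z)$. Let $\Psi^s:=h\,\phi^s_{\tilde G}\,h^{-1}$, extended by the identity to $\R^{2n}\times\R^{2l}$. If $G$ is small enough, $\|\Psi^s-\id\|<r/10$ for all $s\in[0,1]$. We claim that for all $\zeta\in\R^{2n}$ and $|x|\leq r$,
\begin{equation}\label{eq:lift}
(\Psi^s)^{\pm1}(\zeta,x,0)\in\{(\psi^s)^{\pm1}(\zeta)\}\times\R^l\times\{0\}.
\end{equation}
If $\zeta\in f(B_0)$, then \eqref{eq:box} shows that $h^{-1}(\zeta,x,0)$ is a point of $B\times D$ of the form $(f^{-1}(\zeta),x',0)$. On $B\times D$ the flow of $\tilde G$ is $\phi_G^s\times\id$, and \eqref{eq:lift} follows from definition \ref{def:lr}. If $\zeta\notin f(B_0)$, then either $(\zeta,x,0)\notin\co'$, or the $z$-component of its preimage lies outside $B_0$. In both cases $\Psi^s$ fixes $(\zeta,x,0)$ and $\psi^s$ fixes $\zeta$. This proves the claim.

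Let $h_j$ be symplectic embeddings converging to $h$ on compact sets. Their inverses then converge to $h^{-1}$ on compact sets \cite{BO}. For large $j$, the Hamiltonian $\Gamma^j_s:=\tilde G_s\circ h_j^{-1}$, extended by $0$, is smooth and compactly supported. Its flow is $\Psi_j^s=h_j\,\phi^s_{\tilde G}\,h_j^{-1}$. As $j\to\infty$, $\Gamma^j_s\to\tilde G_s\circ h^{-1}$ and $\Psi^s_j\to\Psi^s$, uniformly in all variables. We take $j$ so large that $\|\Psi_j^s-\id\|<r/10$. Below, $o(1)$ denotes a quantity that tends to $0$ with $1/j$, uniformly in $s$ and in the orbit considered.

\step{Step 3: From $K$ to $K\circ\Psi^1_j$.} View $K$ as a Hamiltonian on $\R^{2n}\times\R^{2l}$ that does not depend on $w$, and use the mixed boundary conditions. This does not change $\cb(K)$. Consider the family of localized Hamiltonians $K^s:=K\circ\Psi_j^s$.

Let $(\gamma,\xi)$ be an orbit of $K^s$. By \eqref{eq:mixed}, we can write
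$$\gamma(0)=(\zeta,x_0,0),\qquad\gamma(1)=(\zeta,0,y_1).$$
The path $\delta:=\Psi_j^s\circ\gamma$ is a trajectory of $K$, so its $w$-component is constant. The $w$-component of $\gamma$ therefore varies by at most $r/5$, and $|x_0|\leq r/5$. By \eqref{eq:lift},
$$\delta(0)=(\psi^s(\zeta),x',0)+o(1),\qquad\text{with }|x'|\leq 3r/10.$$
Hence $\delta(1)=(\zeta',x',0)+o(1)$ for some $\zeta'$. Apply $(\Psi^s)^{-1}$, which is uniformly continuous, and use \eqref{eq:lift} again. Comparing with $\gamma(1)$, we find $\zeta=(\psi^s)^{-1}(\zeta')+o(1)$. Thus $\delta$ almost closes up:
$$\delta(1)=\delta(0)+o(1).$$
Now $\partial_sK^s=dK(X_{\Gamma^j_s})\circ\Psi_j^s=-d\Gamma^j_s(X_K)\circ\Psi_j^s$, where $X$ stands for the Hamiltonian vector field. Since the $\Gamma^j_s$ are equicontinuous,
$$\int_\gamma\partial_sK^s\,dt=\Gamma^j_s(\delta(0))-\Gamma^j_s(\delta(1))=o(1).$$
By \eqref{eq:slide}, $\db(\cb(K),\cb(K^1))=o(1)$.

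\step{Step 4: From $K\circ\Psi^1_j$ to $K\circ\psi^1$.} Let $\eps>0$, and choose, independently of $j$, a smooth localized Hamiltonian $K'$ on $\R^{2n}$ with $\|K'-K\circ\psi^1\|\leq\eps$. By \eqref{eq:lift},
\begin{equation}\label{eq:close}
|K'-K^1|\leq\eps+o(1)\quad\text{on }E:=\{y=0,\ |x|\leq r/5\}.
\end{equation}
Let $\alpha$ be a smooth non-increasing function, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. For $\eta>0$, the family
$$L^\theta:=K^1+\alpha\Big(\frac{t-\theta}\eta\Big)(K'-K^1),\qquad\theta\in[-\eta,1+\eta],$$
joins $K^1$ to $K'$.

Let $(\gamma,\xi)$ be an orbit of $L^\theta$. Before time $\theta-\eta$, the path $\gamma$ follows $K'$, so it stays in $\{y=0\}$. After time $\theta+\eta$, it follows $K^1$, so its $w$-component varies by at most $r/5$. As it ends in $\{x=0\}$, it satisfies $|x|\leq r/5$ there. Its speed is bounded independently of $\eta$. So for $|t-\theta|\leq\eta$, the point $\gamma(t)$ is within $O(\eta)$ of $E$, with a constant that may depend on $j$. These are the only times at which $\partial_\theta L^\theta\neq0$, and \eqref{eq:close} gives
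$$\Big|\int_\gamma\partial_\theta L^\theta\,dt\Big|\leq\eps+o(1)+O(\eta).$$
Applying \eqref{eq:slide} and letting $\eta\to0$ with $j$ fixed, we get $\db(\cb(K^1),\cb(K'))\leq\eps+o(1)$. Since $K'$ does not depend on $w$, its mixed and periodic barcodes agree. Combining with step 3 and letting $j\to\infty$, we obtain $\db(\cb(K),\cb(K\circ\psi^1))\leq2\eps$. This holds for all $\eps>0$. \cqfd

\subsection{Proof of proposition \ref{prop:swap}}

The Hamiltonian $K\oplus K_0$ is not compactly supported. The multipliers allow us to cut it off without changing its barcode.

\begin{lemma}\label{le:cut}
Let $K,K_0$ be continuous localized Hamiltonians on $\R^{2k}$, each with one multiplier. Let $\kappa,\kappa_0$ be continuous compactly supported functions, equal to $1$ near $\supp K$ and $\supp K_0$ respectively. Then the localized Hamiltonian
\begin{equation}\label{eq:L}
L:=\kappa_0(z')K(t,z,\xi)+\kappa(z)K_0(t,z',\xi')
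\end{equation}
has barcode $\cb(K)\otimes\cb(K_0)$.
\end{lemma}

\pf After mollification, we may assume that all the data are smooth. Define $L^\theta$ by replacing $\kappa$ and $\kappa_0$ with $1-\theta+\theta\kappa$ and $1-\theta+\theta\kappa_0$. Then $L^0=K\oplus K_0$ and $L^1=L$. At a point where the gradient of the action has norm at most $\frac12$, the two multipliers are bounded. They also force the pieces of trajectory to meet both $\{z\in\supp K\}$ and $\{z'\in\supp K_0\}$. So the actions are uniformly confined.

Let $Y$ be a compact neighbourhood of $\supp K$ near which $\kappa=1$. For $z$ near $\partial Y$, $L^\theta$ does not depend on $z$, so the $z$-component of a trajectory cannot cross $\partial Y$. The $z$-component of an orbit meets $\supp K$, hence stays in $Y$. Likewise, its $z'$-component stays in $\{\kappa_0=1\}$. Thus $\partial_\theta L^\theta$ vanishes along all orbits, and we conclude by \eqref{eq:slide} and \eqref{eq:kunneth}. \cqfd

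We now prove the proposition. The rotations
$$\rho_\theta(z,z'):=(z\cos\theta+z'\sin\theta,\ -z\sin\theta+z'\cos\theta)$$
form a Hamiltonian flow on $\R^{2k}\times\R^{2k}$. For $\theta\in[0,\frac\pi2]$, they send $X\times X_0$ into $(X+X_0)\times\R^{2k}\subset U\times\R^{2k}$. Cutting off the Hamiltonian, we get $\phi\in\ham_c(U\times\R^{2k})$ with $\phi(z,z')=(z',-z)$ on $X\times X_0$.

Choose $\kappa$ and $\kappa_0$ as in lemma \ref{le:cut}, supported in $X$ and $X_0$, and define $L$ by \eqref{eq:L}. It is supported in $X\times X_0$, so $L\circ\phi^{-1}(z,z')=L(-z',z)$ everywhere. With $\tilde f:=f\times\id$, we have
\begin{align*}
L^{\tilde f}&=\kappa_0(z')\,K^f(t,z,\xi)+\kappa^f(z)\,K_0(t,z',\xi'),\\
(L\circ\phi^{-1})^{\tilde f}&=\kappa_0^f(z)\,K(t,-z',\xi)+\kappa(-z')\,K_0^f(t,z,\xi').
\end{align*}
The second Hamiltonian is $L^{\tilde f}\circ(\phi^{-1})^{\tilde f}$. By proposition \ref{prop:conj}, applied to $\tilde f$, the two have the same barcode. The symmetry $z'\mapsto-z'$ acts on discrete actions by $v\mapsto-v$, so it preserves barcodes. Lemma \ref{le:cut} therefore identifies the two barcodes as $\cb(K^f)\otimes\cb(K_0)$ and $\cb(K)\otimes\cb(K_0^f)$. \cqfd

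\section{$\cc^0$-rigidity of the reduction}\label{sec:rig}

\subsection{Reductions and local reductions}

As in \cite{BO,Op2}, a \emph{transversal} in a coisotropic submanifold $C$ is a topological submanifold $N\subset C$ without boundary, of dimension complementary to that of the leaves, with a neighbourhood in which it meets each leaf exactly once. Around any point of $N$ there are Darboux coordinates $(z,x,y)$ in which $C=\{y=0\}$, so that the local leaves are the sets $\{z=\text{const},\ y=0\}$. The restrictions of the maps $z$ to $N$ are the charts that define its symplectic structure.

\begin{lemma}\label{le:lr}
Every reduction $\hat h:N\to h(N)$ is a local reduction. Local reductions include the symplectic diffeomorphisms. They are stable under restriction to open sets, inversion, composition, and multiplication of both symplectic forms by a positive constant.
\end{lemma}

\pf Take coordinates as above, centred at a point of $N$ and at its image. Near the origin, $h$ maps $\{y=0\}$ onto $\{y=0\}$, and it maps local leaves to local leaves by \cite{HLS1}. So the $z$-component of $h(z,x,0)$ depends only on $z$, and it is the expression of $\hat h$ in the two charts. This is definition \ref{def:lr}.

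Symplectic homeomorphisms can be restricted, inverted and composed \cite{BO}. If $h$ and $h'$ represent $f$ and $f'$, with auxiliary factors $\R^{2l}$ and $\R^{2l'}$, then $(h'\times\id_{\R^{2l}})\circ(h\times\id_{\R^{2l'}})$ represents $f'\circ f$, after reordering the factors. A rescaling of the forms is absorbed by a homothety of $\R^{2l}$. The remaining assertions are immediate. \cqfd

In the next two proofs, we translate $U$ so that it is star-shaped with respect to $0$. For $\mu\in(0,1]$, put
$$H_\mu(t,z):=\mu H(t,z/\sqrt\mu),\qquad H_\mu^f:=(H_\mu)^f.$$
For smooth $H$ we have $S_{H_\mu}(v)=\mu S_H(v/\sqrt\mu)$, so this operation multiplies spectra, spectral invariants and barcodes by $\mu$. If $H$ has compact support in $U$, so does $H_\mu$, and $\mu\mapsto H_\mu^f$ is continuous for the uniform norm.

\subsection{Proof of theorem \ref{thm:bar}}

By continuity, we may assume that $G$ and $H$ are smooth. The union of the segments from $0$ to the points of their supports is a compact subset of $U$. Let $X$ be its closed $\eps$-neighbourhood, and $X_0$ the closed ball of radius $\eps$ centred at $0$. For small $\eps$, these sets satisfy the assumptions of proposition \ref{prop:swap}. All the $G_\mu,H_\mu$ are supported in the interior of $X$. Write
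$$\cb_\mu:=\cb(G_\mu,H_\mu)=\mu\,\cb(G,H),\qquad\cb'_\mu:=\cb(G_\mu^f,H_\mu^f).$$

\step{Step 1: Equality after multiplication by a short bar.} Let $H_0\geq0$ be continuous and supported in the interior of $X_0$. Apply proposition \ref{prop:swap} to $K_\eta[G_\mu,H_\mu]$ and $K_\eta[0,H_0]$, and let $\eta\to0$. By \eqref{eq:eta},
$$\cb'_\mu\otimes\cb(0,H_0)=\cb_\mu\otimes\cb(0,H_0^f).$$
First take $H_0=m\chi$, where $\chi$ is a bump. For small $m$, lemma \ref{le:pairs}.(iii) and (iv) show that $\cb(0,H_0)=I_m$ and that $\cb(0,H_0^f)$ contains $I_m$. Hence $\cb'_\mu\otimes I_m$ contains $\cb_\mu\otimes I_m$, as a multiset.

Next take $H_0=m\chi'\circ f$, where $\chi'$ is a bump supported in the interior of $f(X_0)$. This gives the opposite inclusion. All multiplicities are finite, so there is $m_0>0$ such that
\begin{equation}\label{eq:modm}
\cb'_\mu\otimes I_m=\cb_\mu\otimes I_m\qquad\text{for all }m\in(0,m_0]\text{ and }\mu\in(0,1].
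\end{equation}

\step{Step 2: Scaling.} The set $\Sigma:=\spec G\cup\spec H$ is compact and has empty interior. The endpoints of $\cb_\mu$ lie in $\mu\Sigma$. By \eqref{eq:modm} and lemma \ref{le:alg}.(i), so do those of $\cb'_\mu$. The continuous path $\mu\mapsto\mu^{-1}\cb'_\mu$ is therefore constant, by lemma \ref{le:alg}.(iii).

When $\mu\|H-G\|\leq m_0$, no bar of $\cb_\mu$ or $\cb'_\mu$ is longer than $m_0$, by lemma \ref{le:pairs}.(i). Then $\cb'_\mu=\cb_\mu$, by \eqref{eq:modm} and lemma \ref{le:alg}.(ii). So the constant value of the path is $\cb(G,H)$, and $\mu=1$ gives the theorem. \cqfd

\subsection{Proof of theorem \ref{thm:spec}}

We may again assume that $H$ is smooth.

\step{Step 1: Spectrality.} Put $F:=H^f$. We claim that $-c(F)\in\spec H$. This is clear if $c(F)=0$, so assume that $c(F)>0$. Choose smooth functions $\chi,\chi'$ with values in $[0,1]$ and compact supports in $U$ and $U'$, such that $\chi=1$ near $\supp H$, $\chi'=1$ near $\supp F$, and $\chi'\leq\chi^f$. Let $\eps\in(0,c(F))$ be so small that $\eps\chi$ and $\eps\chi'$ have no non-constant periodic trajectory of period at most $1$.

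Let $F'$ be a smooth approximation of $F$, supported in the interior of $\{\chi'=1\}$, with $c(F')>\eps$. For $u\in[0,\eps]$,
$$\spec(F'+u\chi')\subset(\spec F'-u)\cup[-u,0].$$
Since $c(F'+u\chi')\geq c(F')>u$, the continuous function $u\mapsto u-c(F'+u\chi')$ takes its values in $\spec F'$, and is thus constant. Letting $F'\to F$, we get $c(F+\eps\chi')=c(F)+\eps$. Fact \ref{fact}.(i) then gives $c(F+\eps\chi^f)=c(F)+\eps$.

By lemma \ref{le:pairs}.(i) and (ii), the interval $(-c(F)-\eps,-c(F))$ is a bar of $\cb(F,F+\eps\chi^f)$. By theorem \ref{thm:bar}, it is a bar of $\cb(H,H+\eps\chi)$. Therefore
$$-c(F)\in\spec H\cup\spec(H+\eps\chi)\subset\spec H\cup(\spec H-\eps)\cup[-\eps,0].$$
The claim follows when $\eps\to0$.

\step{Step 2: Small Hamiltonians.} Let now $\chi$ and $\chi'$ be bumps centred at $0$ and $f(0)$, and supported in $U$ and $U'$. Fix $m$ so small that lemma \ref{le:pairs}.(iii) applies to $\chi$ and $\chi'$, and lemma \ref{le:pairs}.(iv) applies to $\chi^f$ and $\chi'\circ f$. Let $G$ be a Hamiltonian with $\|G\|<m/8$, supported in the neighbourhood of $0$ on which $\chi=\chi'\circ f=1$. We claim that $c(G^f)=c(G)$.

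By lemma \ref{le:pairs}.(ii), some bar of $\cb(G^f,m\chi^f)$ contains $(-m,-c(G^f))$, and in particular contains $-m/2$. By theorem \ref{thm:bar}, it is a bar of $\cb(G,m\chi)$, so it does not extend beyond $-c(G)$, by lemma \ref{le:pairs}.(iii). Hence $c(G^f)\geq c(G)$. The same argument, applied to $\cb(G,m\chi'\circ f)=\cb(G^f,m\chi')$, gives $c(G)\geq c(G^f)$.

\step{Step 3: Scaling.} By step 1 applied to $H_\mu$, the continuous function $\mu\mapsto-\mu^{-1}c(H_\mu^f)$ takes its values in $\spec H$. It is therefore constant on $(0,1]$. For small $\mu$, step 2 applies to $H_\mu$ and gives $c(H_\mu^f)=c(H_\mu)=\mu\,c(H)$. Hence $c(H^f)=c(H)$.

Finally, $H\mapsto H^f$ is a bijection between the continuous Hamiltonians with compact support in $\Omega$ and those with compact support in $f(\Omega)$. So $c(f(\Omega))=c(\Omega)$. \cqfd

\subsection{Proof of theorem \ref{thm:ns} and of the corollaries}

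Let $f$ be a local reduction from $B(a)$ onto an open subset of $Z(A)$. By theorem \ref{thm:spec} and fact \ref{fact}.(iii),
\begin{equation}\label{eq:ns}
a=c(B(a))=c\big(f(B(a))\big)\leq c(Z(A))=A.
\end{equation}

\noindent{\it Proof of theorem \ref{thm:ns}:} Compose $\hat h$ with the two symplectic embeddings of conjecture \ref{conj}. By lemma \ref{le:lr}, the result is a local reduction from $B(a)$ onto an open subset of $Z(A)$, and \eqref{eq:ns} applies. \cqfd

\noindent{\it Proof of corollary \ref{cor:cap}:} For a symplectic manifold $N$ of dimension $2k$, let $\bar c(N)$ be the supremum of the $a$ for which there is a local reduction from $B(a)$ onto an open subset of $N$. By lemma \ref{le:lr}, $\bar c$ is monotone under symplectic embeddings, homogeneous of degree one in the symplectic form, and invariant under local reductions. By \eqref{eq:ns}, $\bar c(B(1))=\bar c(Z(1))=1$. \cqfd

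\noindent{\it Proof of corollary \ref{cor:prod}:} By invariance of domain, $h(B(a)\times L)$ is open in $Z(A)\times L'$, hence is a smooth submanifold. By \cite{HLS1}, each leaf $\{z\}\times L$ is sent into a leaf $\{f(z)\}\times L'$. If $L$ is closed, its image is open and compact in that leaf, so it is the whole leaf, and $f$ is automatically injective. When $f$ is injective, it is a homeomorphism from $B(a)$ onto an open subset of $Z(A)$. It is a local reduction by the proof of lemma \ref{le:lr}, and \eqref{eq:ns} applies. \cqfd

\begin{remark}\label{rk:inj}
Without the injectivity assumption, corollary \ref{cor:prod} fails even for smooth $h$. Take $L=(-1,1)$ and $L'=\R$. Write $z=(q_1,p_1,z')$, and embed $B(a)$ symplectically in $\{0<p_1<\eps\}$. The map
$$(q_1,p_1,z',x,y)\mapsto(q_1\bmod1,\ p_1-3y,\ z',\ x+3q_1,\ y)$$
is symplectic, preserves $\{y=0\}$, and is injective on $\{|x|<\frac32\}$. For $|y|<\eps/3$, its first two components lie in an annulus of area $3\eps$. It therefore sends $B(a)\times L$ into $Z(4\eps)\times\R$, for any $a$.
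\end{remark}

{\footnotesize
\begin{thebibliography}{CSGO16}

\bibitem[Ban78]{Ba} A. Banyaga. Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique. {\it Comment. Math. Helv.} 53 (1978), 174--227.

\bibitem[BO16a]{BO} L. Buhovsky and E. Opshtein. Some quantitative results in $C^0$ symplectic geometry. {\it Invent. Math.} 205 (2016), 1--56.

\bibitem[BO16b]{BO2} L. Buhovsky and E. Opshtein, with an appendix by J. Bustillo. Quantitative $h$-principle for isotropic embeddings and applications to $C^0$-symplectic geometry. arXiv:1603.02299, version of March 2016.

\bibitem[CG26]{CG} R. Cardona and F. Gironella. $C^0$-Poisson geometry, coisotropic submanifolds, and clean intersection points. arXiv:2602.20388.

\bibitem[Cha84]{Ch} M. Chaperon. Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens. {\it C. R. Acad. Sci. Paris} 298 (1984), 293--296.

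\bibitem[CSGO16]{CSGO} F. Chazal, V. de Silva, M. Glisse and S. Oudot. {\it The structure and stability of persistence modules}. Springer, 2016.

\bibitem[Gui23]{Gu} S. Guillermou. {\it Sheaves and symplectic geometry of cotangent bundles}. Ast\'erisque 440, 2023.

\bibitem[HLS15]{HLS1} V. Humili\`ere, R. Leclercq and S. Seyfaddini. Coisotropic rigidity and $C^0$-symplectic geometry. {\it Duke Math. J.} 164 (2015), 767--799.

\bibitem[HLS16]{HLS2} V. Humili\`ere, R. Leclercq and S. Seyfaddini. Reduction of symplectic homeomorphisms. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016), 633--668.

\bibitem[LSV21]{LSV} F. Le Roux, S. Seyfaddini and C. Viterbo. Barcodes and area-preserving homeomorphisms. {\it Geom. Topol.} 25 (2021), 2713--2825.

\bibitem[Ops09]{Op1} E. Opshtein. $C^0$-rigidity of characteristics in symplectic geometry. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 857--864.

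\bibitem[Ops22]{Op2} E. Opshtein. Symplectic Camel theorems and $\cc^0$-rigidity of coisotropic submanifolds. arXiv:2209.14794.

\bibitem[PS16]{PS} L. Polterovich and E. Shelukhin. Autonomous Hamiltonian flows, Hofer's geometry and persistence modules. {\it Selecta Math.} 22 (2016), 227--296.

\bibitem[PSS17]{PSS} L. Polterovich, E. Shelukhin and V. Stojisavljevi\'c. Persistence modules with operators in Morse and Floer theory. {\it Mosc. Math. J.} 17 (2017), 757--786.

\bibitem[Tra94]{Tr} L. Traynor. Symplectic homology via generating functions. {\it Geom. Funct. Anal.} 4 (1994), 718--748.

\bibitem[Vit92]{Vi} C. Viterbo. Symplectic topology as the geometry of generating functions. {\it Math. Ann.} 292 (1992), 685--710.

\end{thebibliography}
}

\end{document}
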